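# The fastest decay of a passive scalar, and a universal superexponential dissipator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of parabolic equations with bounded drift decay at most double exponentially. We show that for a Hölder, Lipschitz or $C^r$ drift the true limit is $\exp(-e^{C\sqrt t})$. We prove this lower bound on $\mathbb T^d$ and $\mathbb R^d$, and we construct incompressible flows on $\mathbb T^2$ that attain it, with the correct dependence on the amplitude of the flow. We also construct one uniformly smooth incompressible flow under which every mean-zero solution decays faster than exponentially. This answers two questions of Rowan.

## 1. Introduction

How fast can a nonzero solution of

$$\partial_tu-\Delta u=b\cdot\nabla u+vu \tag{1.1}$$

decay when the coefficients stay bounded? The main case is the advection–diffusion equation on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$,

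$$\partial_t\theta=\Delta\theta+b\cdot\nabla\theta,\qquad \operatorname{div}b=0. \tag{1.2}$$

We write $\|\cdot\|$ for the $L^2$ norm, with normalized measure on $\mathbb T^d$. A *flow* is a real divergence-free field that is smooth in $(t,x)$, apart from jumps at a locally finite set of times. As in [R], it is *uniformly smooth* if $\sup_t\|b(t)\|_{C^r}<\infty$ for every $r$. No uniform bound on time derivatives is required.

### Previous results

Miles and Doering [MD], adapting an argument of Poon [P], proved
$$\|\theta(t)\|\ge c\exp(-Ce^{Ct})$$
for bounded and for Lipschitz velocities. Kukavica and Xu [KX] proved this bound on $\mathbb R^d$, $d\ge3$, for bounded drift and small critical or arbitrary subcritical potentials. To our knowledge, no better bound was known for general Lipschitz, or even uniformly smooth, velocities. Exponential lower bounds are known for shears in a fixed direction, for rapidly oscillating periodic flows, and for certain random flows; see [AX], [St] and the references there.

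Rowan [R] disproved the conjecture of [MD] that decay is at most exponential. He constructed particular solutions of (1.2) that decay

- like $\exp(-ce^{ct})$, for a bounded velocity on $\mathbb T^2$;
- like $\exp(-ct^2)$, for a Lipschitz velocity on $\mathbb T^3$;
- at some superexponential rate, for a uniformly smooth velocity on $\mathbb T^4$.

He asked whether a uniformly smooth flow on $\mathbb T^2$ can cause double exponential decay. He also asked whether there is a *universal* flow, causing superexponential decay for all mean-zero data. We show that the answers are no and yes, respectively.

### New results

Let
$$\omega(h)=\operatorname*{ess\,sup}_t\ \sup_{|x-x'|\le h}|b(t,x)-b(t,x')|.$$

**Theorem 1 (lower bound).** *Let $X=\mathbb T^d$ or $\mathbb R^d$, $d\ge1$. Let $b,v$ be bounded, measurable and possibly complex, with $|b|\le U$, where $U>0$. Let $u\in C([0,\infty);L^2(X))\cap L^2_{\rm loc}([0,\infty);H^1(X))$ solve (1.1), with $u(0)\neq0$.*

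*(a) If $\omega(h)=O(h^\alpha)$ with $0<\alpha\le1$, then for all large $t$*
$$\|u(t)\|\ge\exp\Big(-\exp\big(C_*U\sqrt{t/\alpha}\,\big)\Big),$$
*where $C_*$ is an absolute constant.*

*(b) If merely $\omega(h)\to0$ as $h\to0$, then for every $\gamma>0$ we have $\|u(t)\|\ge\exp(-e^{\gamma t})$ for all large $t$.*

**Theorem 2 (sharpness).**

*(a) For every integer $r\ge1$ there is $c_r>0$ with the following property. For every $U>0$ there are a flow on $\mathbb T^2$ with $\sup_t\|b(t)\|_{C^r}\le U$ and a solution of (1.2), with initial datum of the form $\cos(k_0\cdot x)$, such that for all large $t$*
$$\|\theta(t)\|\le\exp\Big(-\exp\big(c_rU\sqrt t\,\big)\Big).$$

*(b) For every function $g(t)=o(\sqrt t)$ there are a uniformly smooth flow on $\mathbb T^2$ and such a solution with $\|\theta(t)\|\le\exp(-e^{g(t)})$ for all large $t$. One can arrange that $\|b(t)\|_{C^r}\to0$ for every $r$.*

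Restoring a diffusivity $\kappa$ by scaling, these theorems determine the fastest decay, as $t\to\infty$, for flows of size $U$ in $C^r$:
$$\log\log\frac1{\|\theta(t)\|}\asymp_r U\sqrt{t/\kappa}.$$

**Theorem 3 (all initial data).** *Let $d\ge2$.*

*(a) There are a uniformly smooth flow on $\mathbb T^d$ and $c,t_0>0$ such that every mean-zero solution of (1.2) satisfies*
$$\|\theta(t)\|\le\exp\big(-c\,t^2/\log^3t\big)\,\|\theta(0)\|\qquad(t\ge t_0).$$

*(b) For every $r$ there is a flow, bounded in $C^r$, for which this holds with $\log^2t$ in place of $\log^3t$.*

*(c) Let $d=2$. For every $r$ there are $U,c,t_0>0$ such that each real mean-zero $L^2$ datum admits a flow with $\sup_t\|b(t)\|_{C^r}\le U$ and $\|\theta(t)\|\le\exp(-e^{c\sqrt t})\|\theta(0)\|$ for $t\ge t_0$.*

**Remarks.**

1. The examples of Theorem 2 extend to $\mathbb T^d$, $d\ge2$, by adding variables. They can also be localized, in the spirit of [KX]. With $h=e^{-\sqrt{1+|x|^2}}$, the function $h\theta$ solves (1.1) on $\mathbb R^d$ with drift $b-2\nabla h/h$ and a bounded potential. So the scale $\exp(-e^{C\sqrt t})$ is sharp on $\mathbb R^d$, $d\ge 2$, as well.

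2. Theorem 3 requires a sufficiently large amplitude. Let $A$ be the norm of the projection of a mean-zero solution onto the first eigenspace, and let $H$ be the norm of the remainder. If $|b|\le U$, then $A'\ge-A-UH$ and $H'\le-2H+UA$. For $U<1/2$ the condition $H<A$ is preserved, and it forces at most exponential decay.

3. We do not claim that the universal rates in Theorem 3(a),(b) are optimal. We do not treat the unbounded potentials of [KX].

### Method

For a solution at frequency $K$, the classical argument gives $\dot K\lesssim U^2K$. Theorems 1 and 2 correspond to the law $\dot K\sim U^2K/\log K$.

Near a single frequency, the heat operator is a Cauchy–Riemann operator in time and one space direction. A Cauchy transform then removes most of the drift. This device is familiar from inverse problems [NSU], [Sa]. We truncate the transform so that it costs a small power of $K$, which the Hölder regularity repays.

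Our examples pass from one Fourier mode to another, as Rowan's do. As in Meshkov's construction [M], we insert or remove a wave where another wave dominates it. The main new step, Proposition 3.1, raises the frequency by a large multiple of $\log K$ at once. It hides a pole inside a space-time bubble where the wave is reversed, and it needs only a shear with bounded spatial derivatives.

For Theorem 3, we show that any one datum can be dissipated very quickly. There is then time to dissipate many basis vectors one after another.

## 2. Proof of Theorem 1

In this section, norms of functions of time and space are taken in all variables.

**Lemma 2.1.** *There is an absolute constant $C_0$ with the following property. Let $\Phi(s)$ be smooth and real on an open interval $J$, with $\Phi''\ge\delta>0$. Let $a:\mathbb R^2\to\mathbb C$ be measurable, with $|a|\le U$. Then for $h\in C_c^\infty(J\times\mathbb R)$,*
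$$\sqrt\delta\,\|h\|\le e^{C_0U^2/\delta}\,\big\|(\partial_s-i\partial_\sigma-\Phi'(s)+a)h\big\|.$$

*Proof.* By mollification we may assume that $a$ is smooth. The operator $\mathcal D=\partial_s-i\partial_\sigma$ has the fundamental solution $E=1/(2\pi(s-i\sigma))$. Fix $\chi\in C_c^\infty(\mathbb R^2)$ equal to $1$ near $0$, and put $E_R=\chi(\cdot/R)E$. Then $\|E_R\|_{L^1}\le CR$, and
$$\mathcal DE_R=\delta_0-R^{-2}\rho(\cdot/R)$$
for a fixed $\rho\in C_c^\infty$. Hence $w=E_R*a$ and $a_R=R^{-2}\rho(\cdot/R)*a$ satisfy
$$\mathcal Dw=a-a_R,\qquad |w|\le CUR,\qquad|\nabla a_R|\le CU/R.$$

Let $T=\mathcal D-\Phi'+a_R$. Choose $R=C'U/\delta$, with $C'$ a large absolute constant. Then
$$T^*T-TT^*=2\Phi''-2\operatorname{Re}\big((\partial_s+i\partial_\sigma)a_R\big)\ge\delta.$$
Therefore
$$\sqrt\delta\,\|e^wh\|\le\|T(e^wh)\|=\|e^w(\mathcal D-\Phi'+a)h\|.$$
The bound on $|w|$ finishes the proof. ∎

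For a real weight $\varphi(t)$, put $L=\partial_t-\Delta-\varphi'-b\cdot\nabla$.

**Proposition 2.2.** *There is $c_1=c_1(d,U,\|v\|_\infty)>0$ with the following property. Let $\varphi$ be smooth on an open interval $I$, with*
$$K^2\le\varphi'\le9K^2,\qquad\varphi''\ge\gamma K^2,\qquad 0<\gamma\le1.$$
*Put $\mu=\sqrt\gamma\,\exp(-64C_0U^2/\gamma)$, and suppose that*
$$\omega(K^{-1/3})+K^{-1/3}\le c_1\mu. \tag{2.1}$$
*Then $K^{1/2}\|g\|\le\|(L-v)g\|$ for all $g\in C_c^\infty(I\times X)$.*

*Proof.* Since $\mu\le1$, taking $c_1$ small forces $K$ to be large. Let $\lambda=K^{1/3}$. Fix a Schwartz function $\psi$ on $\mathbb R^d$ with $\|\psi\|=1$ and with Fourier transform supported in the unit ball. For $\eta\in\mathbb R^d$ define
$$\Pi_\eta g(x)=(2\pi)^{-d/2}\int_{\mathbb R^d}e^{i\eta\cdot z}\lambda^{d/2}\psi(\lambda z)\,g(x-z)\,dz.$$
This is a Fourier multiplier on $X$, supported in $|\xi-\eta|\le\lambda$. Plancherel's theorem in $z$, together with $\omega(|z|)\le(1+\lambda|z|)\,\omega(1/\lambda)$, gives
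$$\int\|\Pi_\eta g\|^2d\eta=\|g\|^2,\qquad\int\|[\Pi_\eta,b]\cdot\nabla g\|^2d\eta\le C\omega(1/\lambda)^2\|\nabla g\|^2. \tag{2.2}$$

We claim that, for every $\eta$, the function $g_\eta=\Pi_\eta g$ satisfies
$$\|Lg_\eta\|\ge\tfrac1{16}\mu K\|g_\eta\|. \tag{2.3}$$

Suppose first that $|\eta|<K/2$ or $|\eta|>4K$. We use the identity
$$\operatorname{Re}\langle Lf,f\rangle=\|\nabla f\|^2-\langle\varphi'f,f\rangle-\operatorname{Re}\langle b\cdot\nabla f,f\rangle. \tag{2.4}$$
For $f=g_\eta$, the right side has modulus at least $\frac12K^2\|g_\eta\|^2$. This gives (2.3).

Now let $K/2\le|\eta|\le4K$. With $D=-i\nabla$, write
$$L=L_\eta+|D-\eta|^2-ib\cdot(D-\eta),\qquad L_\eta=\partial_t+2\eta\cdot D-|\eta|^2-\varphi'-ib\cdot\eta.$$
Put $s=2|\eta|t$ and $e=\eta/|\eta|$. Along each line $x+\sigma e$,
$$L_\eta=2|\eta|\big(\partial_s-i\partial_\sigma-\Phi'(s)-\tfrac i2b\cdot e\big),\qquad\Phi(s)=\varphi(t)+|\eta|^2t.$$
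Here $\Phi''=\varphi''/(4|\eta|^2)\ge\gamma/64$.

Apply Lemma 2.1 to $\zeta(\sigma/R)\,g_\eta(t,x+\sigma e)$, where $0\ne\zeta\in C_c^\infty(\mathbb R)$. Square, integrate over $x\in X$, divide by $R$, and let $R\to\infty$. The result is $\|L_\eta g_\eta\|\ge\frac18\mu K\|g_\eta\|$. On the other hand, by (2.1),
$$\|(L-L_\eta)g_\eta\|\le(\lambda^2+U\lambda)\|g_\eta\|\le(1+U)c_1\mu K\|g_\eta\|.$$
This proves (2.3).

Since $Lg_\eta=\Pi_\eta Lg+[\Pi_\eta,b]\cdot\nabla g$, estimates (2.2) and (2.3) give
$$\mu K\|g\|\le16\|Lg\|+Cc_1\mu\|\nabla g\|.$$
By (2.4), $\|\nabla g\|\le C(K\|g\|+\|Lg\|)$. For small $c_1$ we conclude that $\mu K\|g\|\le C\|Lg\|$. Finally $\mu K\ge K^{2/3}/c_1$, so the term $vg$ can be absorbed. ∎

*Proof of Theorem 1.* Let $t_0$ be large. Choose $\varphi$ on $[-1,\infty)$ with $\varphi(0)=0$ and
$$\varphi'(t)=\begin{cases}\exp(A\sqrt{t+t_0}),\quad A^2=1280\,C_0U^2/\alpha,&\text{in case (a)},\\ \exp(\gamma(t+t_0)),\quad 0<\gamma\le1,&\text{in case (b)}.\end{cases}$$
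On $I_j=(j-1,j+1)$, $j\ge0$, put $K^2=\varphi'(j-1)$. For large $t_0$ we have $0<\varphi''\le\varphi'$, so $K^2\le\varphi'\le9K^2$ on $I_j$.

In case (a), $\varphi''/\varphi'=A^2/(2\log\varphi')$. We may therefore take $\gamma=A^2/(5\log K)$, which gives $\mu=\sqrt\gamma\,K^{-\alpha/4}$. The left side of (2.1) is $O(K^{-\alpha/3})$. In case (b), $\mu$ is a fixed positive number. In both cases (2.1) holds for all $j$ once $t_0$ is large.

Take a partition of unity $\sum_j\zeta(t-j)^2=1$ with $\zeta\in C_c^\infty(-1,1)$. Apply Proposition 2.2 to each $\zeta(t-j)g$ and sum the squares. The errors from $\zeta'$ are absorbed because every $K$ is large. With $g=e^\varphi f$ we obtain
$$\|e^\varphi f\|\le\|e^\varphi(\partial_t-\Delta-b\cdot\nabla-v)f\|,\qquad f\in C_c^\infty((0,\infty)\times X). \tag{2.5}$$
By $L^2$ parabolic regularity, $u\in H^1_tL^2_x\cap L^2_tH^2_x$ locally in $t>0$. By density, (2.5) applies to $f=\chi(t)u$ for $\chi\in C_c^\infty(0,\infty)$.

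Normalize $\|u(0)\|=1$, and choose $\tau>0$ with $\frac12\le\|u(t)\|\le2$ on $[0,3\tau]$. For $T\ge3\tau$, take $\chi=1$ on $[\tau,T]$, with support in $(0,T+1)$. The energy inequality gives $\|u(t)\|\le C\|u(T)\|$ on $[T,T+1]$. Hence
$$\tfrac12\sqrt\tau\,e^{\varphi(2\tau)}\le C_\tau e^{\varphi(\tau)}+Ce^{\varphi(T+1)}\|u(T)\|.$$
Fix $t_0$ so large that the first term on the right is at most half of the left side. Then $\|u(T)\|\ge c\,e^{-\varphi(T+1)}$ for all $T\ge3\tau$. Since $\varphi(T+1)\le(T+1)\varphi'(T+1)$, this proves (a) with $C_*=2\sqrt{1280\,C_0}$. It also proves (b), because $\gamma$ was arbitrary. ∎

## 3. Raising the frequency with a smooth shear

Under the shear $b=(V(t,x_2)/K,0)$, the function $e^{-K^2t+iKx_1}f(t,x_2)$ solves (1.2) exactly when
$$f_t=f_{yy}+iVf. \tag{3.1}$$

**Proposition 3.1.** *Let $r\ge1$ and $N=3(r+6)$. For every sufficiently large integer $m$, put $n=\lceil N\log m\rceil$. There is a real $V\in C_c^\infty((0,4/m)\times\mathbb T)$ with*
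$$\sup_t\|V(t)\|_{C^r}\le C_r\,mn$$
*such that the solution of (3.1) with $f(0)=e^{imy}$ is a positive multiple of $e^{i(m+n)y}$ at time $4/m$.*

*Proof.* Put $k=r+5$, so that $N=3(k+1)$. All constants depend only on $r$. Set
$$s=2mt-3\in[-3,5],\qquad f=e^{-m^2t}F(s,y),\qquad V=2mW.$$
Then (3.1) becomes
$$\mathcal PF:=F_s-\frac1{2m}(F_{yy}+m^2F)=iWF.$$
We need $W$ to be real and $O(n)$ in $C^r$. Below, $C^j$ norms are taken in both variables $(s,y)$, on subsets of $[-5,5]^2$.

Let $F=\exp(\pm imy+p+iq)$, with $p,q$ real and $|q_y|<m$. Direct calculation shows that $\mathcal PF/F$ is purely imaginary if and only if
$$q_y=\pm Q[p],\qquad Q[p]:=\sqrt{m^2-2mp_s+p_{yy}+p_y^2}-m. \tag{3.2}$$
In that case
$$W=q_s\mp p_y-\frac1{2m}(q_{yy}+2p_yq_y). \tag{3.3}$$
If $p=O(n)$ in $C^j$, where $2\le j\le k$, then $Q[p]$ is well defined and is $O(n)$ in $C^{j-2}$. So wherever a single wave dominates, we may prescribe the modulus and solve for the phase.

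**Step 1: a free solution on an annulus.** Put $z=y-is$. We construct a smooth $G$ with $\mathcal PG=0$ on $\{1/5\le|z|\le2\}$ such that
$$G=\begin{cases}e^{-imy}z^{-n}e^{\phi_-},&1/5\le|z|\le1/2,\\ e^{imy}e^{\phi_+},&3/2\le|z|\le2,\end{cases}\qquad\|\phi_\pm\|_{C^k}\le1. \tag{3.4}$$

If $h(s,z)$ is holomorphic in its second argument, then
$$\mathcal P\big(e^{-imy}h(s,y-is)\big)=e^{-imy}\Big(h_s-\frac1{2m}h_{zz}\Big).$$
Take $J=3N+2k+3$ and
$$h=\sum_{j=0}^J\frac1{j!}\Big(\frac s{2m}\Big)^j\partial_z^{2j}z^{-n}.$$
On $\{1/8\le|z|\le3\}$ we have $z^nh=1+O(n^2/m)$ in $C^k$, and
$$\mathcal P(e^{-imy}h)=-\frac{e^{-imy}s^J}{J!\,(2m)^{J+1}}\,\partial_z^{2J+2}z^{-n}.$$
The $C^{k+2}$ norm of this error is at most $Cm^{k+1-J}n^{2J+2}8^n$. This is $O(m^{-k-1})$, since $8^n\le8m^{3N}$.

Multiply the error by a fixed cutoff that is supported in $\{1/8<|z|<3\}$ and equals $1$ near $\{1/5\le|z|\le2\}$. Extend the product from $(-\pi,\pi)^2$ to a function $\mathcal E$ that is $2\pi$-periodic in $y$ and $2\pi$-antiperiodic in $s$. On such functions $\mathcal P$ has the symbol
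$$i\tau+\frac{\xi^2-m^2}{2m},\qquad\tau\in\mathbb Z+\tfrac12,\quad\xi\in\mathbb Z,$$
whose modulus is at least $1/2$. Fourier series and the embedding $H^{k+2}\subset C^k$ give a smooth $\varrho$ with $\mathcal P\varrho=\mathcal E$ and $\|\varrho\|_{C^k}=O(m^{-k-1})$.

Put
$$G=e^{imy}+e^{-imy}h-\varrho.$$
Then $\mathcal PG=0$ on the annulus. On the outer and inner rings in (3.4), respectively, we have in $C^k$
$$e^{-imy}G=1+O\big(m^k(2/3)^n+m^{-1}\big),\qquad e^{imy}z^nG=1+O\big(n^2/m+m^k2^{-n}\big).$$
Since $(2/3)^n\le m^{-k-1}$, this proves (3.4).

**Step 2: filling the hole.** Cover the plane by
$$D_-=\{|z|<1/2\},\qquad\mathcal A=\{2/5<|z|<8/5\},\qquad D_+=\{|z|>3/2\}.$$
Fix smooth real cutoffs $\chi_\pm$. Let $\chi_-$ vanish for $|z|\le1/4$ and equal $1$ for $|z|\ge2/5$. Let $\chi_+$ equal $1$ for $|z|\le8/5$ and vanish for $|z|\ge 9/5$. Define
$$\Phi_-=\chi_-\,(\phi_--n\log|z|)\ \text{ on }D_-,\qquad\Phi_+=\chi_+\phi_+\ \text{ on }D_+.$$
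Both are smooth and $O(n)$ in $C^k$.

Let $\vartheta=\arg z$. The function $e^{in\vartheta}$ and the derivatives of $\vartheta$ are single-valued. Define
$$\widetilde F=\begin{cases}e^{-imy+\Phi_-}&\text{on }D_-,\\ Ge^{in\vartheta}&\text{on }\mathcal A,\\ e^{imy+\Phi_++in\vartheta}&\text{on }D_+,\end{cases}\qquad
\zeta=\begin{cases}-Q[\operatorname{Re}\Phi_-]-\partial_y\operatorname{Im}\Phi_-&\text{on }D_-,\\ -n\vartheta_y&\text{on }\mathcal A,\\ Q[\operatorname{Re}\Phi_+]-\partial_y\operatorname{Im}\Phi_+-n\vartheta_y&\text{on }D_+.\end{cases}$$
The definitions of $\widetilde F$ agree on the overlaps by (3.4). Those of $\zeta$ agree because $\mathcal PG=0$, so that $G$ satisfies (3.2) on each overlap. Thus $\widetilde F$ and $\zeta$ are smooth on $\mathbb R^2$.

Define a real function $\Psi$ by
$$\Psi_y=\zeta,\qquad\Psi(s,-2)=-n\vartheta(s,-2),$$
using the branch $\vartheta(s,-2)\in(\pi/2,3\pi/2)$. Then $\Psi=O(n)$ in $C^{k-2}$. Put $F_0=\widetilde Fe^{i\Psi}$.

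On $D_\pm$, the function $F_0$ satisfies (3.2) by the choice of $\zeta$. On $\mathcal A$ we have $F_0=Ge^{i(\Psi+n\vartheta)}$ and $\partial_y(\Psi+n\vartheta)=0$. Hence, on $\mathcal A$,
$$\mathcal PF_0=i\,\partial_s(\Psi+n\vartheta)\,F_0,$$
including at the zeros of $G$. The resulting potentials agree on the overlaps, since $F_0\ne0$ there. Thus $\mathcal PF_0=iW_0F_0$ on $\mathbb R^2$, where $W_0$ is smooth, real, and $O(n)$ in $C^{k-4}$.

For $|z|\ge2$ we have $F_0=e^{imy+i(\Psi+n\vartheta)}$ and $\partial_y(\Psi+n\vartheta)=0$. Consequently,
$$F_0=e^{imy}\ \text{ if }y\le-2\text{ or }|s|\ge2,\qquad F_0=e^{imy-i\beta(s)}\ \text{ if }y\ge2. \tag{3.5}$$
Here $\beta(s)=-\Psi(s,2)-n\operatorname{Arg}(2-is)$, where $\operatorname{Arg}$ is the principal branch, and $\beta=O(n)$ in $C^{k-2}$.

For $s\le-2$, the line $y\mapsto y-is$ passes above the origin, and our branch of $\vartheta$ continues to $\operatorname{Arg}z$. For $s\ge2$, it passes below the origin, and the branch continues to $\operatorname{Arg}z+2\pi$. Therefore
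$$\beta=0\ \text{ for }s\le-2,\qquad\beta=2\pi n\ \text{ for }s\ge2. \tag{3.6}$$

**Step 3: closing up on the circle.** Fix a smooth $\chi:\mathbb R\times\mathbb T\to[0,1]$ such that

- $\chi=0$ when $s\le3$ and $|y|\le5/2$;
- $\chi=1$ when $s\ge4$;
- $I(s):=\int_0^{2\pi}\chi\,dy>0$ for all $s$.

We choose a real function $a(s)$, with $a(-3)=0$, such that $p=n\,a(s)\chi(s,y)$ satisfies
$$\int_0^{2\pi}Q[p]\,dy=\beta(s). \tag{3.7}$$
After division by $n$, this equation reads
$$-(Ia)'+R_m(s,a,a')=\beta/n.$$
Here $R_m(s,0,0)=0$. Since $n/m\to0$, the function $R_m$ tends to $0$ with all derivatives on compact sets.

The function $I$ is bounded below on $[-3,5]$, and $\beta/n$ is bounded in $C^{k-2}$. On any prescribed bounded range of $a$, the implicit function theorem therefore gives an explicit equation for $a'$ when $m$ is large. It differs by $o(1)$ in $C^{k-2}$ from the linear equation $a'=-(I'a+\beta/n)/I$. Hence the solution exists on $[-3,5]$, is smooth, and is bounded in $C^{k-1}$ uniformly in $m$. By uniqueness and (3.6), it vanishes for $s\le-2$.

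On the strip $-5/2<y<2\pi-2$, put
$$q(s,y)=\int_0^yQ[p](s,y')\,dy',\qquad F=F_0\,e^{p+iq}.$$
Where $s<3$ and $|y|<5/2$, we have $F=F_0$. Where $s>2$ or $y>2$, we have $F=\exp(imy+p+i(q-\beta))$, which satisfies (3.2). These two regions cover the strip. Thus $\mathcal PF=iWF$, with $W$ smooth, real, and $O(n)$ in $C^{k-5}=C^r$.

By (3.5) and (3.7), $F(s,y+2\pi)=F(s,y)$ for $-5/2<y<-2$. So $F$ and $W$ extend smoothly and periodically in $y$.

For $s\le-2$ we have $F=e^{imy}$ and $W=0$. For $s\ge4$, the function $p$ is independent of $y$, and hence so is $Q[p]$. Then (3.6) and (3.7) give $Q[p]=n$. Therefore $F=e^{p(s)}e^{i(m+n)y}$, and $W=0$ by (3.3). ∎

## 4. Proof of Theorem 2

Write $e_k=e^{ik\cdot x}$ for $k\in\mathbb Z^2$, and $\ell^\perp=(-\ell_2,\ell_1)$. A flow of finite duration *steers* $\theta_0$ to $\theta_1$ if the solution starting at $\theta_0$ ends at a nonzero constant multiple of $\theta_1$. We use complex solutions and take real parts at the end. Recall that the solution operators of (1.2) are contractions on $L^2$.

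First we show that small perturbations of a Fourier mode can be created and erased exactly.

**Lemma 4.1.** *Let $r\ge1$, and let $L$ be large depending on $r$. Let $k,\ell\in\mathbb Z^2$ satisfy $|k|,|\ell|\le L$, $k\cdot\ell\ne0$ and $k\cdot\ell^\perp\ne0$. Let $\rho\in C^\infty([0,1]\times\mathbb T)$ satisfy $\|\rho\|_{C^{r+4}}\le L^{-r-11}$, and suppose that*
$$e^{-|k|^2t}e_k\,\big(1+\rho(L^2t,\ell\cdot x)\big)$$
*solves the heat equation. Then one can steer $e_k$ to $e_k(1+\rho(1,\ell\cdot x))$, and one can steer $e_k(1+\rho(0,\ell\cdot x))$ to $e_k$. In each case the duration is $L^{-2}$, the multiple is positive, and $\sup_t\|b(t)\|_{C^r}\le1/L$.*

*Proof.* Put $s=L^2t$, $y=\ell\cdot x$, $a=k\cdot\ell/L^2$ and $\lambda=|\ell|^2/L^2$. Then $|a|,\lambda\in[L^{-2},1]$. For $\theta=e^{-|k|^2t}e_k\,e^{\phi(s,y)}$ we have
$$\frac{\theta_t-\Delta\theta}{\theta}=L^2\mathcal N,\qquad\mathcal N=\phi_s-2ia\phi_y-\lambda(\phi_{yy}+\phi_y^2).$$
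If $\operatorname{Re}\mathcal N=0$, then $\theta$ solves (1.2) with the shear
$$b=\frac{L^2\operatorname{Im}\mathcal N}{k\cdot\ell^\perp}\,\ell^\perp.$$

Let $\chi(s)$ be a fixed cutoff that equals $0$ near one end of $[0,1]$ and $1$ near the other. Put
$$p=\chi\operatorname{Re}\log(1+\rho),\qquad Z=p_s-\lambda(p_{yy}+p_y^2).$$
We seek $\phi=p+c(s)+iq$, with $c$ and $q$ real. The equation $\operatorname{Re}\mathcal N=0$ reads $\lambda q_y^2+2aq_y+c'+Z=0$. Its small root is
$$q_y=\frac a\lambda\Big(\sqrt{1-\lambda a^{-2}(c'+Z)}-1\Big).$$

Let $\varepsilon=L^{-r-11}$. Then $\lambda a^{-2}Z=O(L^4\varepsilon)$ in $C^{r+2}$. By the implicit function theorem, there is a unique small value of $\lambda a^{-2}c'(s)$ for which the right side has mean zero in $y$. This value is smooth in $s$ and is $O(L^4\varepsilon)$ in $C^{r+2}$. Normalize by
$$c(0)=0,\qquad q(s,0)=\chi(s)\operatorname{Im}\log(1+\rho(s,0)).$$
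Then $q$ is periodic and is $O(L^6\varepsilon)$ in $C^{r+2}$. Hence $\|b(t)\|_{C^r}\le C_rL^{r+9}\varepsilon\le1/L$.

Near the end where $\chi=0$, we have $c'=0$ and $\phi=c$. Near the end where $\chi=1$, uniqueness gives $c'=0$ and $\phi=c+\log(1+\rho)$, because $\log(1+\rho)$ satisfies $\mathcal N=0$. The two choices of end give the two assertions. ∎

**Corollary 4.2.** *Let $r,L$ be as above. Let $k,k'\in\mathbb Z^2$ be linearly independent, with $|k|\le L/2$ and $k'\cdot(k-k')>0$. Then $e_k$ can be steered to $e_{k'}$, with $\sup_t\|b(t)\|_{C^r}\le1/L$, in time at most $C_r\log L/(|k|^2-|k'|^2)$.*

*Proof.* The hypothesis implies $|k'|<|k|$ and $k\cdot(k-k')>0$. So Lemma 4.1 applies at both $k$ and $k'$, with $\ell=k-k'$. Let $\varepsilon=L^{-r-12}$. Steer $e_k$ to $e_k+\varepsilon e_{k'}$. Pure diffusion for time $2\log(1/\varepsilon)/(|k|^2-|k'|^2)$ steers this to $e_{k'}+\varepsilon e_k$. Then erase $\varepsilon e_k$. ∎

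For $\delta>0$ and large integers $K$, define
$$m_\delta(K)=\lfloor\delta K/\log K\rfloor,\qquad K'=K+\lfloor m_\delta(K)^2/K\rfloor.$$

**Lemma 4.3.** *For every $r$ there is $B_r$ with the following property. Let $\delta>0$, let $K\ge K(r,\delta)$, and let $m'$ be an integer with $1\le m'\le m_\delta(K')$. There is a flow of duration $\tau=2/\log K$, with $\sup_t\|b(t)\|_{C^r}\le B_r\delta$, that steers $e_{(K,m_\delta(K))}$ to $e_{(K',m')}$. It multiplies the norm of this solution by at most $e^{-4K}$. Moreover,*
$$K<K'\le2K,\qquad\log^2K'-\log^2K\ge\tfrac12\delta^2\tau. \tag{4.1}$$

*Proof.* Since $\log(K'/K)=(1+o(1))\delta^2/\log^2K$, (4.1) holds for large $K$.

Write $m=m_\delta(K)$. Apply Proposition 3.1 repeatedly, with the shears $(V/K,0)$, until we reach $k=(K,m^*)$ with $3m\le m^*\le4m$. The $C^r$ norms of these shears are at most $C_rm\log m/K\le B_r\delta$. There are at most $1+2m/(N\log m)$ steps, each of duration at most $4/m$. Since $N\ge21$, the total time is at most $1/(2\log K)$.

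Let $k'=(K',m_\delta(K'))$. Since $m_\delta(K')=(1+o(1))m$, the vectors $k,k'$ are linearly independent, and
$$k'\cdot(k-k')=-K'(K'-K)+m_\delta(K')\big(m^*-m_\delta(K')\big)\ge(1-o(1))m^2.$$
Corollary 4.2, with $L=4K$, steers $e_k$ to $e_{k'}$ in time $O(m^{-2}\log K)$. If $m'<m_\delta(K')$, a second application steers $e_{k'}$ to $e_{(K',m')}$ in time $O(m^{-1}\log K)$.

At least $1/\log K$ of the allotted time remains. Spend it on pure diffusion. This multiplies the norm by at most $e^{-K^2/\log K}\le e^{-4K}$. ∎

*Proof of Theorem 2.* (a) Take $\delta=U/B_r$. Iterate Lemma 4.3 with $m'=m_\delta(K')$, starting from $e_{k_0}$, where $k_0=(K_0,m_\delta(K_0))$ and $K_0$ is large. Let stage $j$ start at time $t_j$ with first frequency $K_j$, where $t_0=0$.

By (4.1), $K_j\le2^jK_0$, so $t_j\to\infty$. Also $\log^2K_j\ge\delta^2t_j/2$. For $j\ge1$ and $t_j\le t\le t_{j+1}$, it follows that
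$$\|\theta(t)\|\le e^{-4K_{j-1}}\le e^{-K_{j+1}}\le\exp\big(-\exp(\delta\sqrt{t/2})\big). \tag{4.2}$$
Take the real part.

(b) Choose a decreasing sequence $\delta_r>0$ with $B_r\delta_r\le1/r$. At stage $j$, use the parameters $(r_j,\delta_{r_j})$, starting with $r_0=1$. If $r_{j-1}=r$, put $r_j=r+1$ when
$$K_j\ge K(r+1,\delta_{r+1})\quad\text{and}\quad g(t)\le\delta_{r+1}\sqrt{t/2}\ \text{ for all }t\ge t_j.$$
Otherwise put $r_j=r$. The numbers $K_j,t_j$ do not depend on the choice of $m'$ in stage $j-1$, so we may take $m'=m_{\delta_{r_j}}(K_j)$ there.

Then $r_j\to\infty$, and so $\|b(t)\|_{C^r}\to0$ for every $r$. Since $\delta_r$ decreases, (4.2) holds during stage $j$ with $\delta=\delta_{r_j}$. This gives the stated bound once $r_j\ge2$. ∎

## 5. Proof of Theorem 3

We work on $\mathbb T^2$ until the last step.

### Starting from the lowest mode

The next lemma follows the scheme of [R]: empty one mode, wait, and remove the error.

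**Lemma 5.1.** *Let $k_0=(K,m)$ with $K,m\ge1$. Some flow steers $e^{-ix_1}$ to $e_{k_0}$.*

*Proof.* Put $k=(-1,0)$, $\ell=k_0-k$, and $b=A\sin(\ell\cdot x)\,\ell^\perp/(k\cdot\ell^\perp)$. The solution is $\theta=\sum_jf_j(t)e_{k+j\ell}$, where
$$f_j'=-|k+j\ell|^2f_j+\tfrac A2(f_{j-1}-f_{j+1}).$$
In particular, the $f_j$ are real.

As $A\to\infty$, the energy estimate shows that $\theta(s/A)\to e_k\,e^{is\sin(\ell\cdot x)}$ in $L^2$, uniformly for $0\le s\le3$. So $f_j(s/A)$ converges uniformly to the Bessel function $J_j(s)$. We have $J_0(2)>0>J_0(3)$, and $J_1>0$ on $[2,3]$. Hence, for large $A$, there is a time at which $f_0=0$ and $f_1\ne0$.

Switch the flow off at that time. Since $|k+j\ell|>|k_0|$ for $j\ne0,1$, the solution is then a multiple of $e^{-|k_0|^2t}e_{k_0}(1+\rho)$. Here $\rho$ depends only on $t$ and $\ell\cdot x$, and it tends to $0$ with all derivatives. Since $k_0\cdot\ell\ne0$ and $k_0\cdot\ell^\perp\ne0$, Lemma 4.1 erases $\rho$ after a finite wait. ∎

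Combine Lemma 5.1 with the complex solutions of Section 4 and take real parts. We use Theorem 2(a) with $U=1$, and Theorem 2(b) with $g(t)=t^{1/3}$. This gives the following.

**(R)** *There is a flow that, for every large $\Lambda$, reduces the norm of the datum $\cos x_1$ by a factor $e^{-\Lambda}$ within time $C\log^\sigma\Lambda$. One may take $\sigma=2$ and a flow bounded in a prescribed $C^r$, or $\sigma=3$ and a uniformly smooth flow.*

### Removing small errors

Apply Lemma 4.1 with $k=(1,0)$, $\ell=(-1,1)$ and $\rho=\varepsilon e^{iy}$, for a fixed small $\varepsilon\in(0,1/2]$. Taking real parts, we obtain two fixed flows that steer $\cos x_1$ to
$$w=\cos x_1+\varepsilon\cos x_2$$
and back.

From now on, solutions are real and have mean zero, $\Lambda$ is large, and constants do not depend on $\Lambda$. Let $E_\Lambda$ be the space of real trigonometric polynomials with frequencies $0<|k|^2\le\Lambda$. Let $E$ be the orthogonal complement of $w$ in $E_\Lambda$. The orthogonal projection $P$ onto $E$ commutes with $\Delta$. Put
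$$\tau=1/\Lambda,\qquad\eta=e^{-\log^2\Lambda},\qquad Y=\nabla^\perp w\cdot\nabla=\varepsilon\sin x_2\,\partial_1-\sin x_1\,\partial_2.$$

**Lemma 5.2.** *For $\varphi_0\in E$, let $\varphi(t)=e^{(\tau-t)\Delta}\varphi_0$. Then*
$$\|\varphi_0\|\le C\Lambda^{5/2}H,\qquad\text{where }H=\|Y\varphi\|_{L^2((0,\tau)\times\mathbb T^2)}.$$

*Proof.* Put $\rho=\varepsilon\cos x_2-\cos x_1$. Since $[\Delta,Y]=-Y+2\rho\,\partial_1\partial_2$, we have
$$(\partial_t+\Delta+1)Y\varphi=2\rho\,\partial_1\partial_2\varphi.$$
Fix $0\le\chi\in C_c^\infty(0,1)$ with integral $1$, and let $\bar\varphi=\int\Lambda\chi(\Lambda t)\varphi(t)\,dt$. Then $\bar\varphi\in E$, and comparing Fourier coefficients gives $\|\varphi_0\|\le e\|\bar\varphi\|$.

The frequencies of $Y\varphi$ are $O(\sqrt\Lambda)$. Integration by parts in $t$ therefore gives
$$\|Y\bar\varphi\|+\|\rho\,\partial_1\partial_2\bar\varphi\|\le C\Lambda^{3/2}H.$$
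For $f\in E_\Lambda$ we have $\|f\|_\infty^2\le C\Lambda\|f\|^2$. The set $\{|\rho|\le h\}$ has measure at most $Ch$, because $\varepsilon\le1/2$. Taking $h=c/\Lambda$ shows that $\|f\|\le C\Lambda\|\rho f\|$. Thus $\|\partial_1\partial_2\bar\varphi\|\le C\Lambda^{5/2}H$.

Decompose
$$\bar\varphi=a_1\cos x_1+a_2\cos x_2+f_1(x_1)+f_2(x_2)+\varphi^\times.$$
Here $f_j$ is orthogonal to $1$ and $\cos x_j$, and $\varphi^\times$ contains the modes with $k_1k_2\ne0$. Then $\|\varphi^\times\|_{H^1}\le C\|\partial_1\partial_2\bar\varphi\|$. Hence
$$Y(\bar\varphi-\varphi^\times)=(a_2-\varepsilon a_1)\sin x_1\sin x_2+\varepsilon f_1'(x_1)\sin x_2-f_2'(x_2)\sin x_1$$
has norm at most $C\Lambda^{5/2}H$. Its three terms are orthogonal, so this bounds $f_1$, $f_2$ and $a_2-\varepsilon a_1$. Finally, $\bar\varphi\perp w$ gives $a_1+\varepsilon a_2=0$, so $a_1$ and $a_2$ obey the same bound. ∎

**Lemma 5.3.** *If $\|\theta(0)-w\|\le\eta$, there is a flow on $[0,\tau]$ such that $P\theta(\tau)=0$ and $\|b(t)\|_{C^j}\le C_j\Lambda^{j+7}\eta$ for all $j\ge0$.*

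*Proof.* By Lemma 5.2, the operator
$$\mathcal G=\int_0^\tau Pe^{(\tau-t)\Delta}Y^*Ye^{(\tau-t)\Delta}\,dt$$
is invertible on $E$, with $\|\mathcal G^{-1}\|\le C\Lambda^5$. For $z\in E$ put
$$\psi=e^tYe^{(\tau-t)\Delta}\mathcal G^{-1}z,\qquad b=\nabla^\perp\psi.$$
Bernstein's inequality gives $\|b(t)\|_{C^j}\le C_j\Lambda^{j+7}\|z\|$. Also $b\cdot\nabla w=-Y\psi=Y^*\psi$.

The solution with datum $w$ is $e^{-t}w+g$, where
$$g_t=\Delta g+\operatorname{div}(bg)+e^{-t}\,b\cdot\nabla w,\qquad g(0)=0.$$
The energy estimate gives $\|g(t)\|\le C\|b\|_\infty$. Duhamel's formula then gives $\|Pg(\tau)-z\|\le C\|b\|_\infty^2$. The solution with datum $\theta(0)-w$ has norm at most $\eta$. Therefore, for $\|z\|\le2\eta$,
$$\|z-P\theta(\tau)\|\le\eta+C\Lambda^{14}\eta^2\le2\eta.$$
By Brouwer's theorem, the continuous map $z\mapsto z-P\theta(\tau)$ has a fixed point in this ball. At that point $P\theta(\tau)=0$. ∎

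### Steering an arbitrary datum

**Proposition 5.4.** *There are constants $C$ and $M_j$, $j\ge0$, with the following property. For all large $\Lambda$ and every datum with $\|\theta(0)\|\le1$, there is a flow of duration $T\le C\log^2\Lambda$, with $\sup_t\|b(t)\|_{C^j}\le M_j$ for all $j$, such that*
$$\theta(T)=a\cos x_i+\varrho,\qquad i\in\{1,2\},\quad\|a\cos x_i\|\le1,\quad\|\varrho\|\le e^{-\Lambda}.$$

*Proof.* We restart the clock at each step.

*Step 1.* Start with pure diffusion. If $\|\nabla\theta\|^2\ge\Lambda\|\theta\|^2$ throughout $(0,1]$, we are done with $a=0$. Otherwise, stop at a time when this fails. By homogeneity, we may assume that the current state $\theta_1$ satisfies $\|\theta_1\|=1$ and $\|\nabla\theta_1\|^2\le\Lambda$.

*Step 2.* After exchanging the coordinates if necessary, the modes with $k_2\ne0$ carry at least half of $\|\theta_1\|^2$. Let $\theta^\flat$ be the part of $\theta_1$ with $k_2\ne0$ and $|k|^2\le4\Lambda$. Then $\|\theta^\flat\|^2\ge1/4$. So for one choice of $\varphi\in\{\cos x_1,\sin x_1\}$, the function $Z=\theta^\flat(\partial_1\varphi)^2$ satisfies $\langle\theta_1,Z\rangle\ge1/8$.

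Use the steady flow
$$b=\eta\,\nabla^\perp\partial_2^{-1}(\theta^\flat\partial_1\varphi).$$
It satisfies $\|b\|_{C^j}\le C_j\Lambda^{j+1}\eta$ and $-b\cdot\nabla\varphi=\eta Z$. Hence
$$\frac d{dt}\big(e^t\langle\theta,\varphi\rangle\big)=\eta e^t\langle\theta,Z\rangle,\qquad\Big|\frac d{dt}\langle\theta,Z\rangle\Big|\le\|\Delta Z\|+\|b\cdot\nabla Z\|\le C\Lambda.$$
Thus $\langle\theta,Z\rangle\ge1/16$ up to time $c/\Lambda$. During that time, $e^t\langle\theta,\varphi\rangle$ increases by at least $c\eta/(16\Lambda)$. So $|\langle\theta,\varphi\rangle|\ge\eta^2$ either at time $0$ or at time $c/\Lambda$. Stop at such a time.

*Step 3.* Use the steady shear $(0,\sin x_1)$. On functions of $x_1$ alone, the evolution is the heat flow.

On the invariant space of functions with zero mean in $x_2$, the time-one solution operator is compact, so it attains its norm. This norm is at most $e^{-1}$. Equality would force a nonzero solution to stay in the span of $\cos x_2$ and $\sin x_2$, which the equation does not allow. Hence, for some fixed $\nu>0$,
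$$\theta(t)=a_0e^{-t}\cos(x_1-\xi)+O(e^{-(1+\nu)t})\quad\text{in }L^2,$$
with $a_0\ge\eta^2$ and $|\xi|\le\pi$.

After time $C\log^2\Lambda$, the solution is a multiple of $\cos(x_1-\xi)+O(\eta^2)$. The constant velocity $(\xi,0)$, applied for unit time, removes the shift. The fixed flow from $\cos x_1$ to $w$ then yields a multiple of $w+O(\eta^2)$.

*Step 4.* Lemma 5.3 gives a state $a_1w+\varrho$ with $\varrho\perp E_\Lambda$. Both terms have norm at most $1$. As in the Lebeau–Robbiano method [LR], we leave the high frequencies to diffusion: after one unit of time, $\|\varrho\|\le e^{-\Lambda}$. Finally, steer $w$ back to $\cos x_1$. This does not increase the norm of either term.

For each $j$, the quantity $\Lambda^{j+7}\eta$ is bounded uniformly in $\Lambda$. This gives the constants $M_j$. ∎

### Conclusion

Proposition 5.4 followed by (R), with the coordinates exchanged if $i=2$, gives the following.

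**(D)** *For all large $\Lambda$, the norm of any real mean-zero datum can be reduced by a factor $2e^{-\Lambda}$ within time $C\log^\sigma\Lambda$. The flow is bounded in the prescribed $C^r$ if $\sigma=2$, and in every $C^j$ if $\sigma=3$. These bounds do not depend on the datum or on $\Lambda$.*

*Proof of Theorem 3(c).* For each large $j$, apply (D) during $[2^j,2^{j+1}]$, with $\sigma=2$ and $\log\Lambda=c\,2^{j/2}$. Set $b=0$ at all unused times. By any large time $t$, one such interval of length at least $t/4$ has been completed. This gives the bound. ∎

*Proof of Theorem 3(a),(b).* First let $d=2$. Put $N=(\Lambda/\log^\sigma\Lambda)^{1/2}$. Let $\varphi_1,\dots,\varphi_n$ be an orthonormal basis of $E_N$, so that $n\le CN$.

Choose solution operators $S_1,\dots,S_n$ successively: $S_i$ is given by (D) for the datum $S_{i-1}\cdots S_1\varphi_i$. Every $S_i$ is a contraction, so $S=S_n\cdots S_1$ satisfies $\|S\varphi_i\|\le2e^{-\Lambda}$ for all $i$.

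Precede $S$ by pure diffusion for time $\Lambda/N$. Diffusion preserves $E_N$, and it contracts the mean-zero functions orthogonal to $E_N$ by a factor $e^{-\Lambda}$. Thus, on mean-zero functions,
$$\big\|Se^{(\Lambda/N)\Delta}\big\|\le(2\sqrt n+1)e^{-\Lambda}\le e^{-\Lambda/2}.$$
The total duration is at most
$$\Lambda/N+CN\log^\sigma\Lambda\le C(\Lambda\log^\sigma\Lambda)^{1/2}.$$
Take $\Lambda=cT^2/\log^\sigma T$ with $c$ small. For every large $T$, we obtain a flow of duration $T$ whose solution operator, on real or complex mean-zero functions, has norm at most
$$\varepsilon_T=\exp\big(-\tfrac c2\,T^2/\log^\sigma T\big).$$

For $d>2$, apply this flow successively in the planes $(x_i,x_{i+1})$, $i=1,\dots,d-1$. The $i$th solution operator is within $\varepsilon_T$ of $A_ie^{T\Delta}$, where $A_i$ averages in $x_i$ and $x_{i+1}$. The product of the operators $A_ie^{T\Delta}$ annihilates mean-zero functions. So the combined flow has duration $(d-1)T$, and its solution operator has norm at most $(d-1)\varepsilon_T$ on mean-zero functions.

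Use these flows on the intervals $[2^j,2^{j+1}]$ for large $j$, and set $b=0$ before that. By any large time $t$, an interval of length at least $t/4$ has been completed. The choice $\sigma=3$ proves (a), and $\sigma=2$ proves (b). ∎
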